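\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\BV}{\mathrm B\,V}
\newcommand{\SV}{\mathrm S\,V}
\newcommand{\EV}{\mathrm E\,V}
\newcommand{\cB}{\overline{\mathrm B}}
\newcommand{\Ad}{\mathop{\mathrm{Ad}}}
\newcommand{\real}{\mathop{\mathrm{Re}}}
\newcommand{\imag}{\mathop{\mathrm{Im}}}

\title{Interlocked chains, complex hyperbolic disc bundles, and components of quasi-Fuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every closed orientable surface of large genus, the cotangent disc bundle carries infinitely many deformation classes of convex cocompact complex hyperbolic structures with Toledo invariant zero, even modulo the mapping class group. An analogous statement holds for Schottky groups. The classes are kept apart by finite configurations of chains that interlock with their own translates.
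\end{abstract}

\section{Introduction}

Once a manifold is known to carry a geometric structure, one asks in how many essentially different ways it does so. In terms of holonomy, this is a question about the connected components of a space of discrete and faithful representations. For surface groups acting on real hyperbolic $3$-space, the answer is as simple as possible: by Bers's theorem \cite{Bers}, every quasi-Fuchsian group can be deformed, through quasi-Fuchsian groups, to a Fuchsian one.

In the complex hyperbolic plane, describing the quasi-Fuchsian (that is, convex cocompact) representations of a closed surface group is one of the basic problems of the subject \cite{PP}. The known constructions typically yield disc bundles \cite{GKL}, \cite{AGG}, \cite{Bro}, and such constructions motivate the study of relations between special elliptic isometries, and of the connectedness of spaces of relations, by Franco and Grossi \cite{FG}. A complex hyperbolic disc bundle has three evident discrete invariants: the genus of the base, the Euler number, and the Toledo invariant \cite{Tol}. There are reasons to expect that they determine the deformation class. The Toledo invariant classifies the components of the representation variety \cite{Xia}. Together with the normal Euler number, it classifies the components of the space of equivariant minimal immersions \cite{McI}.

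We show that this expectation fails already for the bundle given by an $\mathbb R$-Fuchsian group. Our main result, Theorem \ref{thm:main}, states that, {\it for every sufficiently large genus, the convex cocompact complex hyperbolic structures on the cotangent disc bundle with Toledo invariant zero form infinitely many connected components modulo the mapping class group.} All the groups involved are conjugate to $\mathbb R$-Fuchsian ones by homeomorphisms of the closed ball. In particular, their limit sets are unknotted, and no topological invariant of the action can tell the components apart. The same phenomenon occurs for Schottky groups (Theorem \ref{thm:schottky}). Moreover, any Schottky group can be held almost motionless inside a surface group along an entire component (Theorem \ref{thm:frozen}).

The obstruction is a mechanical one, in the spirit of the stuck polygonal unknots of \cite{CJ}. In Section \ref{sec:locks}, we show that a finite family of chains, required only to keep its linking numbers, can behave like a rigid jigsaw piece. If the piece interlocks with its image under an isometry, then the isometry can hardly move. Free subgroups of a convex cocompact group have Cantor limit sets, so the role of chains has to be played by limit sets of bordered surface groups with short boundary and almost maximal Toledo invariant. These remain close to chains only as long as the boundary holonomy is under control. The main point is that they can exert this control themselves, by locking a high power of their own boundary holonomy (Section \ref{sec:almost}). Section \ref{sec:plumbing} realizes such a mechanism in a handlebody. In Section \ref{sec:necklaces}, a necklace of reflections in complex geodesics turns the handlebody into a disc bundle. Finally, in Section \ref{sec:infinite}, we lock arbitrarily high powers of one more element without increasing the genus.

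The closest earlier result that we know of is due to Kapovich \cite[Theorem 11.14]{Kap}, who found convex cocompact M\"obius groups on $\mathbb S^5$ that are quasiconformally conjugate but cannot be deformed into each other. He asked whether this can happen for real Schottky groups \cite[Question 7.2]{Kap}; see also \cite{Seo}. Our argument depends on the Toledo invariant and says nothing about that case. Necklaces go back to \cite{GLT}, and related groups of complex reflections appear in \cite{DG} and \cite{Gra}. The plumbing of Section \ref{sec:plumbing} is a form of Klein--Maskit combination, and the sequence of cyclic groups in Section \ref{sec:infinite} is modelled on J\o rgensen's classical example. Our lower bounds for the genus come from compactness arguments and are not explicit.

\section{Complex hyperbolic geometry}\label{sec:prelim}

We follow \cite{Gol} and the notation of \cite{FG}. Let $V:=\mathbb C^3$ with $\langle x,y\rangle:=x_1\overline y_3+x_2\overline y_2+x_3\overline y_1$. The negative, isotropic, and positive points of $\mathbb PV$ form $\BV$, $\SV$, and $\EV$. Put $\cB:=\BV\cup\SV$ and $G:=\PU(2,1)$, and let $\mathfrak g$ be the Lie algebra of $G$. We normalize the curvature of $\BV$ to lie in $[-4,-1]$ and fix a point $o\in\BV$.

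A point $p\in\EV$ is polar to a complex geodesic $L_p$, whose ideal boundary is the {\it chain\/} of $p$. The reflection in $L_p$ is denoted by $R^p$. Let
$$Q(p,q):=\frac{\langle p,q\rangle\langle q,p\rangle}{\langle p,p\rangle\langle q,q\rangle}-1.$$
The chains of distinct points $p,q$ meet iff $Q(p,q)=0$; we then say that $p$ and $q$ {\it touch.} Otherwise, their linking number is $\pm1$ when $Q(p,q)<0$ and $0$ when $Q(p,q)>0$.

Horospherical coordinates $(z,t,u)\in\mathbb C\times\mathbb R\times[0,\infty)$ on $\cB\setminus\{\infty\}$ describe the point $\big((-|z|^2-u+it)/2,z,1\big)$. We use the translations, rotations, and dilations
\begin{gather*}
T_{\zeta,s}(z,t,u):=\big(z+\zeta,t+s+2\imag(\zeta\overline z),u\big),\\
O_\theta(z,t,u):=(e^{i\theta}z,t,u),\qquad D_\lambda(z,t,u):=(\lambda z,\lambda^2t,\lambda^2u).
\end{gather*}
A chain missing $\infty$ has a centre $(z,t)$ and a radius $r$, its polar point being $\big((r^2-|z|^2+it)/2,z,1\big)$. We take $(z,t,r)$ as Euclidean coordinates on this part of $\EV$.

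For a torsion-free group $\Gamma$, let $\CC(\Gamma)$ be the space of faithful representations $\rho:\Gamma\to G$ with discrete convex cocompact image. Equivalently, $M_\rho:=(\BV\cup\Omega)/\rho\Gamma$ is compact, where $\Omega\subset\SV$ is the domain of discontinuity \cite{Bow}. This space is open, and orbit maps are quasi-isometric embeddings with locally uniform constants \cite{GW}. The diffeomorphism type of $M_\rho$ is locally constant by the Ehresmann--Thurston principle. We call $\rho\in\CC(\Gamma)$ {\it Schottky\/} if $M_\rho$ is a {\it handlebody,} i.e., is diffeomorphic to a boundary sum of copies of $\mathbb S^1\times B^3$.

A {\it geometric structure\/} is an atlas with values in open subsets of $\cB$ and transition maps in $G$.

\begin{lemma}\label{lemma:complete}
A compact connected manifold with a geometric structure is isomorphic to $M_\rho$, where $\rho$ is its holonomy. In particular, $\rho$ is faithful and convex cocompact.
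\end{lemma}

\begin{proof}
Boundary points are infinitely far from interior ones, so the interior is complete and its universal cover develops isometrically onto $\BV$. The developing map is also injective on the boundary, since otherwise two disjoint neighbourhoods would have images overlapping in $\BV$. So, the holonomy group acts properly and cocompactly on the union of $\BV$ with an open subset of $\SV$, which must then be the whole domain of discontinuity.
\end{proof}

Chuckrow's theorem \cite[Lemma 1.1]{GM} says that a limit of discrete faithful representations of a nonabelian free group in $G$ is discrete and faithful.

\begin{lemma}\label{lemma:margulis}
For every $d$ there exists $\mu(d)>0$ with the following property. If two noncommuting elements of a discrete free group $\Gamma\subset G$ move $x\in\BV$ by at most $d$, then every nontrivial element of $\Gamma$ moves $x$ by at least $\mu(d)$.
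\end{lemma}

\begin{proof}
Take $x=o$. A nontrivial element generates a free group of rank $2$ with one of the two given ones. A sequence of counterexamples would therefore converge to a discrete free group with a generator fixing $o$, which is absurd.
\end{proof}

The Toledo invariant $\tau(\rho)$ of a representation $\rho:\pi_1\Sigma\to G$ is defined for every compact oriented surface $\Sigma$ with $\chi(\Sigma)<0$. We need the following results of Burger, Iozzi, and Wienhard \cite{BIW}.

\smallskip

(T1) $\tau$ is continuous, is additive under cutting along essential simple closed curves, and satisfies $|\tau|\leqslant|\chi(\Sigma)|$.

(T2) $\tau(\rho)=|\chi(\Sigma)|$ iff $\rho$ preserves a complex geodesic and acts on it as the holonomy of a complete hyperbolic structure on the oriented interior of $\Sigma$.

(T3) Let $\gamma_j$ be the coherently oriented boundary curves and let $\lambda_j$ be the eigenvalue, at a fixed point in $\cB$, of a lift of $\rho\gamma_j$ to $\SU(2,1)$. Then $3\pi\tau(\rho)\equiv\pm\sum\arg\lambda_j^3\pmod{2\pi}$.

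\section{Interlocked chains}\label{sec:locks}

Let $\Gamma_0\subset G$ be a torsion-free discrete group whose domain of discontinuity $\Omega$ is nonempty, is connected, and misses $\infty$. Let $b=(b_1,\dots,b_s)$ be a tuple of nontrivial elements of $\Gamma_0$. Take a smooth closed ball $K\subset\Omega$ with pairwise disjoint $\Gamma_0$-translates and a finite set $\mathcal C\subset\EV$, $|\mathcal C|\geqslant2$, whose chains are pairwise disjoint and lie in the interior of $K$.

A {\it position\/} is a pair $(\Phi,b')$ consisting of a map $\Phi:\mathcal C\to\EV$ and a tuple $b'\in G^s$. The group $G$ acts on positions by $h(\Phi,b'):=(h\Phi,hb'h^{-1})$. The {\it deviation\/} of a position close to $(\mathrm{id},b)$ is the largest of the numbers $|\Phi c-c|$ and $|\log(b'_jb_j^{-1})|$. A position is {\it admissible\/} if
$$Q(\Phi c,\Phi c')\,Q(c,c')>0\ \text{ for }c\ne c',\qquad Q(\Phi c,b'_j\Phi c')>0\ \text{ for all }c,c',j.$$
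Chains in disjoint balls are unlinked, so $(\mathrm{id},b)$ is admissible.

\begin{defi}
The triple $(\mathcal C,K,\varepsilon)$ is a {\it lock\/} for $b$ if every admissible position of deviation $\leqslant\varepsilon$ is $G$-equivalent to one of deviation $<\varepsilon$. We always take $\varepsilon$ so small that the positions of deviation $\leqslant\varepsilon$ form a compact set.
\end{defi}

Let $\langle x,x\rangle=1$. The points touching $x$ are $y=x+\alpha\xi$, where $\xi$ is in the chain of $x$ and $0\ne\alpha\in\mathbb C$. Any two points of the pencil $x+\mathbb C\xi$ touch. For $v\in x^\perp\simeq\mathrm T_x\EV$, a direct calculation gives
\begin{equation}\label{eq:dQ}
d_1Q(x,y)v=2\real\big(\overline\alpha\langle v,\xi\rangle\big),\qquad Q(x,x+v)=-\langle v,v\rangle+O(|v|^3),
\end{equation}
where $d_1,d_2$ denote the partial differentials. The first formula has two consequences.

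\smallskip

(a) If $x$ touches a point of an open set $\mathcal O$, then the covectors $d_1Q(x,y)$, with $y\in\mathcal O$ touching $x$, span $\mathrm T_x^*\EV$.

(b) If $y=x+\alpha\xi$ and $x'=x+\beta\xi$ with $\beta\notin\mathbb R\alpha$, then $d_2Q(x,y)$ and $d_2Q(x',y)$ are linearly independent.

\begin{lemma}\label{lemma:killing}
Let $Y$ be a continuous vector field on a connected open set $\mathcal O\subset\EV$ such that
\begin{equation}\label{eq:flex}
d_1Q(x,y)Y(x)+d_2Q(x,y)Y(y)=0
\end{equation}
whenever $x,y\in\mathcal O$ touch. Then $Y$ is induced by an element of $\mathfrak g$.
\end{lemma}

\begin{proof}
The claim is local. Equation \eqref{eq:flex} is linear and $G$-invariant, so convolution with smooth functions supported near $1\in G$ approximates $Y$ by smooth solutions. Since $\mathfrak g$ is finite-dimensional, we can assume $Y$ smooth.

Let $q$ be the metric $\langle v,v\rangle$ on $\EV$, of real signature $(2,2)$. Take $y=x+s\xi$ in \eqref{eq:flex}. By \eqref{eq:dQ}, the left side equals $-s^2(\mathcal L_Yq)(\xi)+O(s^3)$. Hence, $\mathcal L_Yq$ vanishes on the null cone of $q$, that is, $\mathcal L_Yq=fq$ for some function $f$. By conformal invariance, the squared norm $N$ of the Weyl tensor satisfies $YN=-2fN$. As for the Fubini--Study metric, whose curvature tensor has the same algebraic form, $N$ is a nonzero constant. So, $f=0$. It remains to recall that the local Killing fields of the symmetric space $\EV$ come from $\mathfrak g$.
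\end{proof}

\begin{prop}\label{prop:locks}
There exist locks for $b$ with arbitrarily small $\varepsilon$.
\end{prop}

\begin{proof}
We first shape the jigsaw piece. The chains of $p_\pm:=(0,\pm1,1)$ have centres $(\pm1,0)$ and radius $1$, and meet at the origin $0$. Except for this point, they lie in the interiors of the half-balls $B_\pm:=\{\pm\real z\geqslant0,\ |z|^2+t^2\leqslant9\}$. For $X\in\mathfrak g$, seen as a vector field on $\SV$, we have
$$\nu(X):=\frac d{ds}\Big|_{s=0}Q(p_-,e^{sX}p_+)=4\real dz\big(X(0)\big).$$
Put $\nu_h:=\nu\circ\Ad h^{-1}$. Then $\nu_{hD_\lambda}=\nu_h/\lambda$ and $\nu_{hO_\pi}=-\nu_h$. Fix a small open ball in $\Omega$ that is disjoint from its translates. By analyticity and the simplicity of $\mathfrak g$, the $\nu_h$ with $h(0)$ in this ball span $\mathfrak g^*$. So, for each $j$, there is a finite set $\mathcal H_j$ of such $h$ for which the $\nu_h$ span $\mathfrak g^*$ with positive coefficients. Perturbing, we make all the points $h(0)$ distinct. Replacing $h$ by $hD_\lambda$, we make the sets $h(B_-\cup B_+)$ pairwise disjoint and contained in the small ball.

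Join the interiors of the half-balls $hB_-$ and $b_j^{-1}hB_+$, $h\in\mathcal H_j$, by thin tubes along a tree in general position. We obtain an open $3$-cell $K^\circ\subset\Omega$ disjoint from its translates. Call $hp_-$ and $b_j^{-1}hp_+$ the {\it contact points.} The chain of a contact point is a limit of chains lying in $K^\circ$, and it meets a tiny chain lying in $K^\circ$. Connect these tiny chains by finitely many paths of chains in $K^\circ$. Let $\mathcal O\subset\EV$ be the open Euclidean neighbourhood of the union of the paths, of so small a radius that all the chains of $\overline{\mathcal O}$ lie in $K^\circ$. Let $\mathcal Y$ be the union of $\overline{\mathcal O}$ and the contact points. Every $x\in\mathcal Y$ touches a point of $\mathcal O$. Indeed, a point of $\overline{\mathcal O}$ lies in a closed ball with interior in $\mathcal O$, and the null directions span the tangent space.

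Choose finite sets $\mathcal C_n$ at Hausdorff distance $\leqslant n^{-2}$ from $\mathcal Y$ whose chains are pairwise disjoint and lie in $K^\circ$, hence in the interior of a smooth ball $K_n\subset K^\circ$. We claim that $(\mathcal C_n,K_n,1/n)$ is a lock for large $n$. If not, there are, for infinitely many $n$, admissible positions
$$\Phi_nc=c+Y_n(c)/n,\qquad b'_{j,n}=\exp(X_{j,n}/n)\,b_j,\qquad|Y_n|,|X_{j,n}|\leqslant1,$$
that are not equivalent to positions of deviation $<1/n$. For distinct $c,c'\in\mathcal C_n$ with $Q(c,c')=O(n^{-2})$, admissibility and Taylor's formula give
\begin{equation}\label{eq:oneside}
\mathrm{sign}\,Q(c,c')\cdot\big(d_1Q(c,c')Y_n(c)+d_2Q(c,c')Y_n(c')\big)\geqslant-o(1).
\end{equation}

Let us show that the $Y_n$ are asymptotically equicontinuous in $\mathcal O$. Take $x,x',y\in\mathcal O$ as in (b), and points $c_n\to x$ and $c'_n\to x'$ of $\mathcal C_n$. By (b) and the density of $\mathcal C_n$, there are $y_n\in\mathcal C_n$, $y_n\to y$, such that $Q(c_n,y_n)$ and $Q(c'_n,y_n)$ are $O(n^{-2})$ and have any prescribed signs. Choose opposite signs and add the two inequalities \eqref{eq:oneside}. The terms containing $Y_n(y_n)$ cancel up to $O(|x-x'|)$. Using both choices of opposite signs, we obtain
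$$\limsup\big|d_1Q(x,y)\big(Y_n(c_n)-Y_n(c'_n)\big)\big|\leqslant C|x-x'|$$
with $C$ independent of $x'$. Apply this to two sequences $c_n,\tilde c_n\to x$ with the same $c'_n$, let $x'\to x$, and use (a). It follows that $Y_n(c_n)-Y_n(\tilde c_n)\to0$.

By the Arzel\`a--Ascoli argument, after passing to a subsequence there is a continuous field $Y$ on $\mathcal O$ such that $Y_n(c_n)\to Y(x)$ whenever $c_n\to x\in\mathcal O$. We can also assume $X_{j,n}\to X_j$. Both signs occur in \eqref{eq:oneside} near any touching pair, so $Y$ satisfies \eqref{eq:flex}. By Lemma \ref{lemma:killing}, $Y\in\mathfrak g$. Now let $c_n\to x\in\mathcal Y$ and $Y_n(c_n)\to v$ along a subsequence. The same reasoning gives $d_1Q(x,y)(v-Y(x))=0$ for all $y\in\mathcal O$ touching $x$, so $v=Y(x)$ by (a). Therefore, $Y_n-Y\to0$ uniformly on $\mathcal C_n$.

Finally, apply the inequality $Q(\Phi_nc,b'_{j,n}\Phi_nc')>0$ to points $c,c'$ within $n^{-2}$ of $hp_-$ and $b_j^{-1}hp_+$. In the limit, $\nu_h\big(X_j+\Ad(b_j)Y-Y\big)\geqslant0$ for all $h\in\mathcal H_j$. So, $X_j=Y-\Ad(b_j)Y$. This means that $\exp(-Y/n)$ sends the $n$-th position to one of deviation $o(1/n)$, a contradiction.
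\end{proof}

\section{Almost maximal representations}\label{sec:almost}

Let $\Sigma_0$ be a compact oriented surface of genus $p\geqslant1$ with two coherently oriented boundary curves $\gamma_1,\gamma_2$, and let $S:=\pi_1\Sigma_0$. The maximal Toledo invariant is $2p$.

\begin{defi}
A {\it $d$-anchor\/} of $\rho\in\CC(S)$ is the polar point of the complex geodesic containing the axis of $\rho(a^{-1}a')$, where $\rho a$ and $\rho a'$ move $o$ by less than $d$ and $a,a'\in S$ are standard generators of an essential embedded pair of pants (so that $a,a',aa'$ represent its boundary curves).

A {\it limit lattice\/} of a sequence $\rho_n\in\CC(S)$ is the image of a limit $\sigma=\lim\rho_n\circ e_n$, where the $e_n:\pi_1\Sigma'\to S$ are induced by essential orientation-preserving embeddings of a compact surface $\Sigma'$, and $\sigma$ acts on a complex geodesic as the holonomy of a finite area structure on the interior of $\Sigma'$.
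\end{defi}

\begin{lemma}\label{lemma:lattice}
Let $q_n$ be $d$-anchors of $\rho_n\in\CC(S)$. Assume that $\tau(\rho_n)\to2p$ and that the translation lengths of $\rho_n\gamma_1,\rho_n\gamma_2$ tend to $0$. Then, along a subsequence, $q_n\to q\in\EV$ and there is a limit lattice acting on $L_q$.
\end{lemma}

\begin{proof}
The restrictions of $\rho_n$ to the pairs of pants defining the $q_n$ subconverge. Among the surfaces $\Sigma'$ with essential embeddings extending those of the pants and such that $\rho_n\circ e_n$ converges along a subsequence, take one that maximizes three times the genus plus the number of boundary curves. By (T1), the limit $\sigma$ has maximal Toledo invariant. By (T2), it uniformizes $\Sigma'$ in a complex geodesic $L_q$. Since $a^{-1}a'$ is not peripheral, its image under $\sigma$ is loxodromic with axis in $L_q$. So, $q_n\to q$.

Suppose that $\sigma\alpha$ is loxodromic for a boundary curve $\alpha$ of $\Sigma'$. For large $n$, this curve is not parallel to $\partial\Sigma_0$. Let $Z$ be the component of the complement of $\Sigma'$ adjacent to $\alpha$. We claim that there is an essential simple arc in $Z$, from $\alpha$ to a boundary curve $\beta$ of $Z$, such that the two axes it connects are at bounded distance. If $Z$ is an annulus, these axes coincide. Otherwise, by \cite[Theorem 1.2]{Sag}, there is a hyperbolic metric on $Z$ whose geodesic boundary lengths are the translation lengths under $\rho_n$, together with an equivariant $1$-Lipschitz map from its universal cover to $\BV$. This map sends boundary geodesics onto axes. The area of $Z$ is at most $4\pi p$ and the length of $\alpha$ is bounded below. So, the maximal collar of $\alpha$ has bounded width and provides the arc.

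After twisting about $\alpha$, the axis at the other end of the arc meets a fixed ball about $o$. By Lemma \ref{lemma:margulis}, the translation length of $\beta$ is bounded below. Hence, $\beta$ is a boundary curve of $\Sigma'$, which we can assume independent of $n$, and $\sigma\beta$ is loxodromic. Adding a neighbourhood of the arc to $\Sigma'$ (or all of $Z$, if it is an annulus) adds one generator to $\pi_1\Sigma'$. Its image under $\rho_n$ can be taken bounded. Indeed, if $\beta\ne\alpha$, we twist about $\beta$; if $\beta=\alpha$, the arc and a subarc of $\alpha$ form a loop of bounded length. This contradicts the choice of $\Sigma'$. So, all boundary curves are cusps.
\end{proof}

\begin{lemma}\label{lemma:wall}
Let $\Delta,\Delta'$ be subgroups of a discrete subgroup of $G$ that uniformize finite area surfaces in complex geodesics $L,L'$. If any nontrivial $a\in\Delta$ and $a'\in\Delta'$ generate a free group of rank $2$, then $\partial L\cap\partial L'=\varnothing$.
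\end{lemma}

\begin{proof}
Let $\xi\in\partial L\cap\partial L'$. It cannot be a parabolic point of both groups, because a discrete group fixing $\xi$ is virtually nilpotent. So, it is a conical point of, say, $\Delta$. There are $x_n\to\xi$ on a ray in $L$ and $a_n\in\Delta$ with $a_nx_n$ bounded. Take $x'_n$ on a ray in $L'$ ending at $\xi$ with $\mathrm{dist}(x_n,x'_n)\to0$. A geodesic determines its complex geodesic, so $a_nL'\to L$. Since $L'/\Delta'$ has finite area, some nontrivial $a'_n\in\Delta'$ move $x'_n$ by a bounded amount. By discreteness, we can assume that $a_na'_na_n^{-1}$ is constant. It preserves every $a_nL'$, hence $L$. So, $a'_n$ preserves $L$ and has a power in $\Delta$, a contradiction.
\end{proof}

For $h\in G$, let $\Lambda(h)$ be the maximum of $|\log\lambda^3|$ over the eigenvalues $\lambda$ of a lift of $h$ to $\SU(2,1)$, where $\log$ is the principal branch. This is a continuous class function that bounds the translation length from above.

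Fix three locks $(\mathcal C_i,K_i,\varepsilon_i)$, $i=0,1,2$, and regard the $\mathcal C_i$ as disjoint sets. Locks $1$ and $2$ are locks for the single element $T_{0,1}$ of $\langle T_{0,1}\rangle$, with $\varepsilon_i$ so small that $\Lambda(b')\leqslant1$ for all positions of deviation $\leqslant\varepsilon_i$. Lock $0$ is arbitrary and may be absent.

Let $F$ be a finitely generated free group having $S$ as a free factor. Put $w_1:=\gamma_1^k$ and $w_2:=\gamma_2^k$, and let $w_0$ be a tuple in $F$ of the length required by lock $0$. Take $f_c\in F$, $c\in\mathcal C_i$, such that, for each $i$, the cosets $f_cS$ are distinct from one another and from all the cosets $wf_{c'}S$, where $c,c'\in\mathcal C_i$ and $w$ is an entry of $w_i$. Let $\mathcal U$ be the set of all $\rho\in\CC(F)$ with the following properties.

\smallskip

(L1) $\tau(\rho|_S)>2p-\frac13$ and $\Lambda(\rho\gamma_1),\Lambda(\rho\gamma_2)<5\pi/k$.

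(L2) For each $i$, there are a conjugate $\rho'$ of $\rho$ and $d$-anchors $\Phi c$ of the representations $s\mapsto\rho'(f_csf_c^{-1})$, $c\in\mathcal C_i$, such that the position $(\Phi,\rho'w_i)$ is admissible and has deviation $<\varepsilon_i$.

\begin{prop}\label{prop:clopen}
For every sufficiently large $d$, there is $k_0$, depending only on $d$, $\Sigma_0$, and the locks, such that $\mathcal U$ is a union of connected components of $\CC(F)$ whenever $k\geqslant k_0$.
\end{prop}

\begin{proof}
Let $r$ bound the distance from $o$ to $L_q$ for all $q$ within $\varepsilon_i$ of $\mathcal C_i$. Consider the complete orientable surfaces of curvature $-4$ and area $\leqslant\pi p$. Every point of such a surface lies on an essential loop of length less than some $d_1$. Put $\mu:=\mu(d_1+4r)$. The pointed surfaces with no essential loop of length $<\mu$ at the base point form a compact family in the geometric topology. So, each of them contains an essential pair of pants whose standard generators, based at that point, have lengths less than some $d_2$. We take $d\geqslant d_2+2r$.

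Clearly, $\mathcal U$ is open. Suppose that, for some $k_n\to\infty$ and some choices of the remaining data, there are $\rho_n\in\overline{\mathcal U}\setminus\mathcal U$, the closure being taken in $\CC(F)$.

The representation $\rho_n$ satisfies (L1) and (L2) with all inequalities replaced by weak ones. To see this, consider $\rho\in\mathcal U$ near $\rho_n$ and write $\rho'=h\rho h^{-1}$. The point $h^{-1}o$ is moved by less than $d$ by nontrivial elements of two distinct conjugates $f_cSf_c^{-1}$ and $f_{c'}Sf_{c'}^{-1}$. The orbit maps are uniformly quasi-isometric, and neighbourhoods of $f_cS$ and $f_{c'}S$ in $F$ have finite intersections. So, $h$ is bounded, and the pairs of pants defining the anchors range over a finite set. We can therefore pass to the limit $\rho\to\rho_n$.

Let $\lambda$ be an eigenvalue of $\rho_n\gamma_i$. Since $\Lambda(\rho_n\gamma_i^{k_n})\leqslant1$, the number $k_n\log\lambda^3$ is within $1$ of $2\pi\sqrt{-1}\,\mathbb Z$. Its modulus is at most $5\pi$, hence at most $4\pi+1$. By (T3), $\tau(\rho_n|_S)$ is within $10/(3k_n)$ of $\frac23\mathbb Z$. Being at least $2p-\frac13$, it is at least $2p-10/(3k_n)$ for $k_n>10$. Thus, (L1) holds for large $n$, and the hypotheses of Lemma \ref{lemma:lattice} are satisfied. So, (L2) fails for some $i$, which we can assume fixed.

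Conjugate the $\rho_n$ as in the weak form of (L2) for this $i$. By Lemma \ref{lemma:margulis}, the groups $\rho_nF$ subconverge geometrically to a discrete group. By Lemma \ref{lemma:lattice}, the positions subconverge to a position $(\Phi,b')$ of deviation $\leqslant\varepsilon_i$, and the limit group contains a limit lattice $\Delta_c$ acting on $L_{\Phi c}$ for every $c\in\mathcal C_i$. A free factor is malnormal, so nontrivial elements of distinct conjugates of $S$ generate a free group of rank $2$. By Chuckrow's theorem, this persists in the limit. Hence, Lemma \ref{lemma:wall} applies to $\Delta_c,\Delta_{c'}$ for $c\ne c'$ and to $\Delta_c,b'_j\Delta_{c'}b_j'^{-1}$ for all $c,c'$. None of the weak inequalities defining admissibility is then an equality, that is, $(\Phi,b')$ is admissible. By the definition of a lock, after one more conjugation its deviation is $<\varepsilon_i$.

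This conjugation may spoil the bound $d$, so we choose new anchors. Let $o_c$ be the projection of $o$ to $L_{\Phi c}$. For $c'\ne c$, both $\Delta_c$ and $\Delta_{c'}$ contain nontrivial elements that move $o_c$ by less than $d_1+4r$. By Lemma \ref{lemma:margulis} applied to $\rho_nF$, every nontrivial element of $\Delta_c$ moves $o_c$ by at least $\mu$. So, $L_{\Phi c}/\Delta_c$ contains an essential pair of pants whose standard generators move $o$ by less than $d_2+2r\leqslant d$. Its images under the embeddings $e_n$ give $d$-anchors converging to $\Phi c$. Hence, $\rho_n$ satisfies (L2) for large $n$, a contradiction.
\end{proof}

\section{Plumbing and Schottky groups}\label{sec:plumbing}

Keep the three locks of Section \ref{sec:almost}. Thicken their balls to $K_i^+:=K_i\times[0,u_i]\subset\cB$, where $0<u_i<1$. If lock $0$ is present, call a Schottky representation $\rho_0$ of a free group $F_0$, with a tuple $w_0$ of nontrivial elements of $F_0$, {\it adapted\/} if $K_0^+$ embeds in $M_{\rho_0}$ and $(\mathrm{id},\rho_0w_0)$ has deviation $<\varepsilon_0$.

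\begin{prop}\label{prop:plumbing}
There is a surface $\Sigma_0$ such that, for every large $d$, every large $k$, and every adapted $(\rho_0,w_0)$, the representation $\rho_0$ extends to a Schottky representation $\rho\in\mathcal U$ of a free group $F\supset F_0*S$, for suitable $f_c$. The rank of $F$ does not depend on $k$. The manifold $M_\rho$ is obtained from $M_{\rho_0}$ by a geometric surgery inside $K_0^+$ that does not depend on $\rho_0$.
\end{prop}

\begin{proof}
For $c\in\mathcal C_i$, let $\mathbb D_c\subset L_c$ be the open disc of radius $R$ about the projection of $o$. Let $U_c\subset\cB$ be the complement of the preimage of $\mathbb D_c$ under the orthogonal projection. In suitable coordinates on the unit ball, $U_c=\{|z_1|\geqslant\tanh R\}$. It is a half-tubular neighbourhood of the chain of $c$, and its frontier is a solid torus. Take $R$ so large that the $U_c$, $c\in\mathcal C_i$, are pairwise disjoint and lie in the relative interior of $K_i^+$.

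Let $m:=\sum|\mathcal C_i|$. Take a finite area surface of curvature $-4$ with two cusps that contains $m$ disjoint embedded closed discs of radius $R$; its topological type is our $\Sigma_0$. Uniformize it in a complex geodesic $L$ by a subgroup of $\SU(1,1)\subset G$. By (T3), the traces of $\gamma_1,\gamma_2$ in $\SU(1,1)$ have the same sign. We can multiply the representation by any character of $S$ with values in the rotations about $L$, and a character takes arbitrary mutually inverse values on $\gamma_1,\gamma_2$. So, reversing both curves if necessary, we arrange that $\gamma_i$ acts as $O_{\pm2\pi/k}T_{0,1/k}$ in some horospherical coordinates at the $i$-th cusp. Then $\gamma_i^k=T_{0,1}$ and $\Lambda(\gamma_i)=4\pi/k$.

Change these coordinates by a long horizontal translation. This keeps $T_{0,1}$ and moves $L$ far from $K_i^+$. Now $K_i^+$ is disjoint from $\gamma_i^jK_i^+$ for all $j\ne0$. For $k\nmid j$, their projections to the $z$-plane are disjoint; for $k\mid j$, this is part of the definition of a lock. Moreover, $K_i^+$ projects into as small a horodisc of $L$ as we wish. Hence, $K_1^+$, $K_2^+$, and the preimages of the $m$ discs embed disjointly in the quotient. All of this involves only a compact part of the surface, so it remains true when we open the cusps slightly, keeping the character. We obtain a convex cocompact representation of $S$ that satisfies (L1) and sends $\gamma_i^k$ arbitrarily close to $T_{0,1}$ in the $i$-th coordinates. Its quotient is $N\simeq\Sigma_0\times B^2$.

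Label the discs by the points $c$, and choose isometries sending a lift of the $c$-th disc to $\mathbb D_c$. From $N\sqcup M_{\rho_0}$, remove the preimages of the discs and the interiors of the $U_c$. Glue the resulting solid tori in pairs by the chosen isometries. The two removed sets in each pair are complementary in $\cB$, so we obtain a compact connected manifold $M$ with a geometric structure. By Lemma \ref{lemma:complete}, $M=M_\rho$.

Let $\Sigma_0^\circ$ be $\Sigma_0$ minus the $m$ discs. Since $\Sigma_0$ has boundary, $\Sigma_0^\circ$ is obtained from collars of the $m$ new circles by attaching $1$-handles. Removing the $U_c$ does not change the diffeomorphism types of $M_{\rho_0}$ and of the balls $K_1^+,K_2^+$. So, $M$ is obtained from these three pieces by attaching $m$ collars along solid tori and then some $1$-handles, including those that account for the frontiers of $K_1^+$ and $K_2^+$. Hence, $M$ is a handlebody. The $m$ circles are contractible in the balls $K_i^+\setminus\bigcup U_c$. By van Kampen's theorem, $F:=\pi_1M$ is the free product of $F_0$, $S$, and a free group of rank $m-1$ (of $S$ and a free group of rank $m$, if lock $0$ is absent).

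The gluing isometries are the holonomies of elements $f_c\in F$. In the coordinates of the $i$-th lock, $f_cSf_c^{-1}$ preserves $L_c$, so all its anchors equal $c$. The required cosets are distinct because the corresponding complex geodesics are. The generators of a fixed pair of pants move the centres of the $m$ lifted discs by amounts bounded independently of $k$. So, $d$-anchors exist for large $d$, and $\rho$ satisfies (L2).
\end{proof}

The {\it systole\/} of $\rho\in\CC(\Gamma)$ is the least translation length of a nontrivial element. For a component of $\CC(\Gamma)$, the supremum of the systole is positive and invariant under $\mathrm{Aut}\,\Gamma$. We call it the {\it thickness\/} of the component.

\begin{thm}\label{thm:schottky}
For every sufficiently large $r$, the Schottky representations of the free group $F_r$ in $\PU(2,1)$ form infinitely many connected components modulo $\mathrm{Aut}\,F_r$.
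\end{thm}

\begin{proof}
Omit lock $0$. By Propositions \ref{prop:clopen} and \ref{prop:plumbing}, for every large $k$ the fixed group $F$ has a component of Schottky representations on which (L1) holds. Its thickness is at most $5\pi/k$, so infinitely many thicknesses occur. For larger ranks, add generators by Klein combination; restriction to $F$ sends components into components.
\end{proof}

\section{Necklaces and disc bundles}\label{sec:necklaces}

Let $\pi_g$ be the fundamental group of the closed oriented surface of genus $g\geqslant2$. A representation in $\CC(\pi_g)$ is {\it $\mathbb R$-Fuchsian\/} if its image lies in a conjugate of $\PO(2,1)$. Its quotient is the cotangent disc bundle of the surface.

\begin{defi}
Let $\mathcal Q_g$ be the set of all $\rho\in\CC(\pi_g)$ with $\tau(\rho)=0$ that admit an orientation-preserving diffeomorphism $M_\rho\to M_{\rho'}$, inducing the identity on $\pi_g$, with $\rho'$ $\mathbb R$-Fuchsian.
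\end{defi}

The set $\mathcal Q_g$ is a union of components of $\CC(\pi_g)$. A diffeomorphism as above lifts to an equivariant quasi-isometry, which extends to the limit sets. So, the actions of $\rho$ and $\rho'$ on $\cB$ are topologically conjugate.

We now describe a standard piece. Let $A_s:=T_{\sqrt2s,0}$, let $q_0$ be the polar point of the chain of centre $0$ and radius $1$, and put $q_j:=A_jq_0$. Consecutive $q_j$ are orthogonal. On the real plane $\{\imag z=t=0\}$, the $R^{q_j}$ act as the reflections in the sides of an infinite right-angled polygon. They generate a group $W$ whose defining relations say that they are involutions and that consecutive ones commute. Put $W_n:=W\rtimes\langle A_n\rangle$. The group $W_1$ is a lattice in $\PO(2,1)$ with one cusp.

Let $\mathcal R$ be the ideal boundary of the real plane. The orthogonal projection makes $\cB\setminus\mathcal R$ a closed disc bundle over this plane. Let $Z_0$ be a large Euclidean half-ball about the origin in $\{\real z=0\}$, and let $\mathcal T:=\bigcup A_sZ_0$. The projection commutes with the $A_s$ and the $D_\lambda$. So, the exterior of the tube $\mathcal T$ projects into a precisely invariant horodisc, and the part of $\mathcal T$ over that horodisc is compact modulo $A_1$. Removing from $\cB\setminus\mathcal R$ all $W$-translates of the exterior of $\mathcal T$, we obtain a simply connected set $\widetilde P$ on which $W_1$ acts properly and cocompactly. The compact orbifold $P_n:=\widetilde P/W_n$ has fundamental group $W_n$. Its frontier is the solid torus $\partial\mathcal T/\langle A_n\rangle$, where $\partial\mathcal T$ is the frontier of $\mathcal T$.

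\begin{lemma}\label{lemma:necklace}
Let $\kappa\subset\partial M_\rho$ be a Legendrian knot. For every large even $n$, replacing a half-tubular neighbourhood of $\kappa$ by $P_n$, according to the contact framing, gives an orbifold with a geometric structure extending that of the rest of $M_\rho$. The bound for $n$ is uniform over a family of knots that converge smoothly together with the geometric structures near them. If $\rho$ takes values in $\PO(2,1)$ and $\kappa$ is covered by an arc of $\mathcal R$, then the new holonomy can be taken in $\PO(2,1)$.
\end{lemma}

\begin{proof}
Lift the knot to $\kappa:\mathbb R\to\SV$ with $\kappa(s+1)=w\kappa(s)$. The group $G$ acts transitively on the nonzero contact vectors, with contractible stabilizers. So, there is a smooth $E:\mathbb R\to G$ with $E(s+1)=wE(s)$ such that $E(s)$ sends the velocity of $A_t(0)$ at $t=0$ to $\kappa'(s)$. Put $E_n(s):=E(s/n)D_{1/n}$. The element $E^{-1}E'$ is the generator of $A_t$ plus an element of the Lie algebra of the stabilizer of $0$. The operator $\Ad D_n$ multiplies the former by $n$ and is bounded on the latter. Hence,
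\begin{equation}\label{eq:frame}
E_n(s)^{-1}E_n(s+t)\to A_t
\end{equation}
in the $C^1$ sense for bounded $t$, uniformly in $s$. For large $n$, the map $A_sx\mapsto E_n(s)x$, $x\in Z_0$, identifies $\mathcal T/\langle A_n\rangle$ with a thin half-tubular neighbourhood of $\kappa$, according to the contact framing.

For even $j$, put $q'_j:=E_n(j)q_0$. For odd $j$, let $q'_j$ be the point orthogonal to $q'_{j-1}$ and $q'_{j+1}$. By \eqref{eq:frame}, $E_n(j)^{-1}q'_j\to q_0$ uniformly in $j$. So, $R^{q_j}\mapsto R^{q'_j}$ and $A_n\mapsto w$ define a homomorphism $\psi:W_n\to G$. Define $a:W_1\to G$ by $a(vA_j):=\psi(v)E_n(j)$ for $v\in W$. Then $a(vh)=\psi(v)a(h)$ for all $v\in W_n$. Moreover, $a(h)^{-1}a(hh')\to h'$ uniformly in $h$, as one checks for the generators $h'=A_1$ and $h'=R^{q_0}$.

Fix a relatively compact open subset of $\cB\setminus\mathcal R$ whose $W_1$-translates cover $\widetilde P$. Consider the following $G$-valued functions: the constant $a(h)h^{-1}$ on the $h$-th translate; the function $m_0(A_sx):=E_n(s)A_s^{-1}$, $x\in\{\real z=0\}$, near $\partial\mathcal T$; and the function $\psi(v)m_0(v^{-1}\,\cdot\,)v^{-1}$ near $v\,\partial\mathcal T$, for $v\in W$. Where defined, each of these functions $m$ satisfies
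\begin{equation}\label{eq:close}
a(h)^{-1}m(hx)h\to1
\end{equation}
in the $C^1$ sense on compact sets, uniformly in $h\in W_1$. Take a subordinate $W_1$-invariant partition of unity $\{\varphi_i\}$ that gives weight $1$ to $m_0$ near $\partial\mathcal T$. Average the functions by solving $\sum\varphi_i\log(m^{-1}m_i)=0$ for $m$. By \eqref{eq:close} and the implicit function theorem, there is a unique nearby solution for large $n$. It is smooth and satisfies \eqref{eq:close}. The equation is invariant under left and right multiplication, so $m(vx)=\psi(v)m(x)v^{-1}$ for $v\in W_n$.

The map $x\mapsto m(x)x$ is therefore a $\psi$-equivariant local diffeomorphism $\widetilde P\to\cB$ preserving ideal boundaries. Near $\partial\mathcal T$, it is the above parameterization of the neighbourhood of $\kappa$. This gives the geometric structure. All estimates depend only on bounds for $E$ and on the size of an embedded neighbourhood of $\kappa$. In the real case, we take $E(s)\in\PO(2,1)$.
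\end{proof}

Let $\rho$ be a Schottky representation of a free group $F$ of rank $r\geqslant2$. Let $\rho'$ be a convex cocompact representation in $\PO(2,1)$ uniformizing, in the real plane, the interior of a compact orientable surface $\Sigma$ with $\chi(\Sigma)=1-r$. The ideal boundary of $\Sigma$ is a Legendrian link in the boundary of the handlebody $M_{\rho'}\simeq\Sigma\times B^2$. Call a Legendrian link in $\partial M_\rho$ {\it real\/} if it is the image of this one under an orientation-preserving diffeomorphism $M_{\rho'}\to M_\rho$ that respects the contact framings.

\begin{prop}\label{prop:closing}
Real links exist. Given a real link, for every large $g$ there are an embedding $F\subset\pi_g$ and an extension of $\rho$ to an element of $\mathcal Q_g$. The bound for $g$ depends only on $r$ and on the bounds in Lemma \ref{lemma:necklace} for the components of the link.
\end{prop}

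\begin{proof}
The boundaries of $M_\rho$ and $M_{\rho'}$ are strictly pseudoconvex, so their contact structures are fillable, hence tight \cite{Gei}. A connected sum of copies of $\mathbb S^1\times\mathbb S^2$ has a unique positive tight contact structure up to isotopy \cite{Eli}, \cite{Col}. So, any orientation-preserving diffeomorphism $M_{\rho'}\to M_\rho$ is isotopic to one that is contact on the boundary. This produces a real link.

Apply Lemma \ref{lemma:necklace} to all components of a real link, with even numbers $n_i$, and to the corresponding knots in $\partial M_{\rho'}$, with the same numbers. The two resulting orbifolds are diffeomorphic. By van Kampen's theorem, their fundamental group is that of the $2$-orbifold obtained from $\Sigma$ by turning the $i$-th boundary curve into a right-angled polygon with $n_i$ mirror sides. Map this group onto $(\mathbb Z/2)^2$ by killing $F$ and sending the reflections alternately to the two generators. The kernel contains $F$ and is a closed orientable surface group $\pi_g$ with $2g-2=4(r-1)+\sum n_i$. Every large $g$ occurs.

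The corresponding fourfold covers are diffeomorphic compact manifolds with geometric structures. By Lemma \ref{lemma:complete}, their holonomies lie in $\CC(\pi_g)$. The first extends $\rho$, and the second is $\mathbb R$-Fuchsian. Finally, conjugation by a reflection reverses the orientation of the surface and is realized by an element of $G$. So, $\tau=-\tau=0$.
\end{proof}

\begin{thm}\label{thm:frozen}
Let $\rho_0$ be a Schottky representation of a free group $F_0$, and let $\mathcal N$ be a neighbourhood of $\rho_0$. For every large $g$, there are an embedding $F_0\subset\pi_g$ and a component of $\mathcal Q_g$ all of whose elements restrict to conjugates of elements of $\mathcal N$.
\end{thm}

\begin{proof}
The limit set of $\rho_0$ is totally disconnected, so the domain of discontinuity is connected; we can assume that it misses $\infty$. Take as lock $0$ a lock for the image of a basis $w_0$ of $F_0$, with $\varepsilon_0$ and $u_0$ small. Extend $\rho_0$ by Propositions \ref{prop:plumbing} and \ref{prop:closing}. By Proposition \ref{prop:clopen}, the component of the extension restricts into $\mathcal U$, and (L2) gives the claim.
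\end{proof}

\section{Infinitely many components}\label{sec:infinite}

In Theorem \ref{thm:frozen}, the genus depends on $\rho_0$. To keep it fixed, we use a single lock for a whole sequence of cyclic groups. Let $\delta:=T_{0,4\pi}$, $b:=T_{1,0}$, and $\Gamma_0:=\langle\delta,b\rangle\simeq\mathbb Z^2$. Put $N_\infty:=(\cB\setminus\{\infty\})/\Gamma_0$.

\begin{lemma}\label{lemma:cyclic}
There are loxodromic $\delta_l\to\delta$ with $\delta_l^l\to b$ such that, for large $l$, any given compact subset of $N_\infty$ embeds in $N_l:=M_{\langle\delta_l\rangle}\simeq\mathbb S^1\times B^3$ by a boundary-preserving map $e_l$ whose lift converges smoothly to the identity.
\end{lemma}

\begin{proof}
Put $z_l:=i\sqrt l$, $\theta_l:=(2\pi+l^{-1/2})/l$, and $s_l:=-2\sin l^{-1/2}$. First take the parabolic isometry $\delta_l:=T_{z_l,0}O_{\theta_l}T_{0,s_l}T_{z_l,0}^{-1}$. Then
$$\delta_l^j=T_{\zeta,t}\,O_{j\theta_l},\qquad\zeta=(1-e^{ij\theta_l})z_l,\qquad t=js_l+2l\sin j\theta_l.$$
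So, $\delta_l\to\delta$ and $\delta_l^l\to b$. Suppose that $\delta_l^j$, $j=j(l)$, fails to move a fixed compact subset of $\cB\setminus\{\infty\}$ off itself. Then $\zeta$ and $t$ are bounded. The first bound gives $j\theta_l=2\pi a+O(l^{-1/2})$ with $a\in\mathbb Z$. The second then gives $j=O(l)$, so $a$ is bounded. For $j':=j-al$, the isometry $\delta_l^{j'}$ is bounded and $j'\theta_l=O(l^{-1/2})$. Its vertical part is $(4\pi+o(1))j'$, so $j'$ is bounded.

Now replace $\delta_l$ by a very close loxodromic isometry preserving the same complex geodesic. Projecting to this geodesic shows that, on a given compact set away from its chain, no new exponents $j$ appear. By a diagonal choice, we retain the following: the homomorphisms $\Gamma_0\to\langle\delta_l\rangle$ given by $\delta\mapsto\delta_l$, $b\mapsto\delta_l^l$ converge to the inclusion, and the elements failing to move a given compact set off itself are images of a fixed finite subset of $\Gamma_0$. The first property yields the maps $e_l$, by the averaging used in Lemma \ref{lemma:necklace}. The second shows that they are injective for large $l$.
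\end{proof}

\begin{thm}\label{thm:main}
For every sufficiently large $g$, the space $\mathcal Q_g$ has components of arbitrarily small thickness. In particular, the convex cocompact complex hyperbolic structures with Toledo invariant zero on the cotangent disc bundle of the closed surface of genus $g$ form infinitely many connected components modulo the mapping class group.
\end{thm}

\begin{proof}
Take as lock $0$ a lock for $b\in\Gamma_0$, with $\varepsilon_0$ so small that $\Lambda(b')\leqslant1$ for all positions of deviation $\leqslant\varepsilon_0$. For large $l$, the cyclic group $\langle\delta_l\rangle$ with $w_0:=\delta_l^l$ is adapted. Fix $\Sigma_0$, $d$, and $k$ for which Propositions \ref{prop:clopen} and \ref{prop:plumbing} hold. We obtain Schottky representations $\rho_l$ of a fixed group $F$, with quotients $M_l$. By (L2), the generator of $F_0$ has translation length at most $1/l$ on the whole component of $\rho_l$. It remains to find real links in $\partial M_l$ for which the bounds in Lemma \ref{lemma:necklace} do not depend on $l$.

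We use the theory of convex surfaces \cite{Gei}, \cite{Hon}. In $\partial N_\infty$, enlarge $K_0$ slightly to a ball with convex boundary; by tightness, its dividing set is connected. Take a Legendrian knot that misses this ball and is smoothly isotopic to a vertical circle. Join a thin standard neighbourhood of the knot to the ball by a contact $1$-handle. We obtain a solid torus $\Theta\supset K_0$ with convex boundary and two longitudinal dividing curves. Put $\Theta^+:=\Theta\times[0,1]$. We can take the embeddings $e_l$ to be the identity near $K_0^+$ and, by Gray's theorem, contact near $\Theta$.

The image of a vertical circle under $e_l$ is $C^1$-close to a closed orbit of the loxodromic one-parameter group through $\delta_l$. So, the core of $e_l\Theta$ is isotopic to $\mathbb S^1\times\{\mathrm{pt}\}$ in $\partial N_l\simeq\mathbb S^1\times\mathbb S^2$, and $N_l$ is obtained from $e_l\Theta^+$ by attaching a collar along the frontier. Let $C$ be the result of performing the surgery of Proposition \ref{prop:plumbing} on $\Theta^+$. The $e_l$ extend to embeddings $C\to M_l$, contact on the ideal boundary, and each $M_l$ is $e_lC$ with a collar attached.

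Fix one large $l_0$. The closure of $\partial N_{l_0}\setminus e_{l_0}\Theta$ is a tight solid torus with convex boundary and two longitudinal dividing curves. Up to a small isotopy of its boundary, such a solid torus is a standard neighbourhood of a Legendrian knot \cite{Hon}, so a contact isotopy shrinks it into any neighbourhood of that knot. Hence, a real link in $\partial M_{l_0}$ can be moved off it by a Legendrian isotopy. It then has the form $e_{l_0}\kappa$ for a Legendrian link $\kappa$ in the ideal boundary of $C$. Away from the frontier of $C$, the map $e_le_{l_0}^{-1}$ agrees with a diffeomorphism $M_{l_0}\to M_l$. So, $e_l\kappa$ is real for every large $l$. These links converge smoothly, together with the geometric structures near them.

By Proposition \ref{prop:closing}, there is $g_0$ such that, for all $g\geqslant g_0$ and all large $l$, the representation $\rho_l$ extends to an element of $\mathcal Q_g$. The component of this element restricts into the component of $\rho_l$, so its thickness is at most $1/l$. Since thickness is positive and invariant under the mapping class group, there are infinitely many orbits of components.
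\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGG} S.~Anan'in, C.~H.~Grossi, N.~Gusevskii, Complex hyperbolic structures on disc bundles over surfaces, {\it Int. Math. Res. Not.} (2011), 4295--4375.
\bibitem{Bers} L.~Bers, Simultaneous uniformization, {\it Bull. Amer. Math. Soc.} 66 (1960), 94--97.
\bibitem{Bow} B.~H.~Bowditch, Geometrical finiteness with variable negative curvature, {\it Duke Math. J.} 77 (1995), 229--274.
\bibitem{Bro} S.~Bronstein, Almost-Fuchsian representations in $\PU(2,1)$, arXiv:2411.16261.
\bibitem{BIW} M.~Burger, A.~Iozzi, A.~Wienhard, Surface group representations with maximal Toledo invariant, {\it Ann. of Math.} 172 (2010), 517--566.
\bibitem{CJ} J.~Cantarella, H.~Johnston, Nontrivial embeddings of polygonal intervals and unknots in $3$-space, {\it J. Knot Theory Ramifications} 7 (1998), 1027--1039.
\bibitem{Col} V.~Colin, Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues, {\it C. R. Acad. Sci. Paris} 324 (1997), 659--663.
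\bibitem{DG} F.~Dutenhefner, N.~Gusevskii, Complex hyperbolic Kleinian groups with limit set a wild knot, {\it Topology} 43 (2004), 677--696.
\bibitem{Eli} Y.~Eliashberg, Contact $3$-manifolds twenty years since J.~Martinet's work, {\it Ann. Inst. Fourier} 42 (1992), 165--192.
\bibitem{FG} F.~A.~Franco, C.~H.~Grossi, Special elliptic isometries, relative $\SU(2,1)$-character varieties, and bendings, arXiv:1908.10434.
\bibitem{Gei} H.~Geiges, {\it An Introduction to Contact Topology,} Cambridge University Press, 2008.
\bibitem{Gol} W.~M.~Goldman, {\it Complex Hyperbolic Geometry,} Oxford University Press, 1999.
\bibitem{GKL} W.~M.~Goldman, M.~Kapovich, B.~Leeb, Complex hyperbolic manifolds homotopy equivalent to a Riemann surface, {\it Comm. Anal. Geom.} 9 (2001), 61--95.
\bibitem{GM} W.~M.~Goldman, J.~J.~Millson, Local rigidity of discrete groups acting on complex hyperbolic space, {\it Invent. Math.} 88 (1987), 495--520.
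\bibitem{Gra} J.~Granier, {\it Groupes discrets en g\'eom\'etrie hyperbolique: aspects effectifs,} thesis, Universit\'e de Fribourg, 2015.
\bibitem{GLT} M.~Gromov, H.~B.~Lawson, W.~Thurston, Hyperbolic $4$-manifolds and conformally flat $3$-manifolds, {\it Publ. Math. IH\'ES} 68 (1988), 27--45.
\bibitem{GW} O.~Guichard, A.~Wienhard, Anosov representations: domains of discontinuity and applications, {\it Invent. Math.} 190 (2012), 357--438.
\bibitem{Hon} K.~Honda, On the classification of tight contact structures I, {\it Geom. Topol.} 4 (2000), 309--368.
\bibitem{Kap} M.~Kapovich, Kleinian groups in higher dimensions, arXiv:math/0701370.
\bibitem{McI} I.~McIntosh, On the connected components of the moduli space of equivariant minimal surfaces in $\mathbb{CH}^2$, arXiv:2107.03814.
\bibitem{PP} J.~R.~Parker, I.~D.~Platis, Open sets of maximal dimension in complex hyperbolic quasi-Fuchsian space, {\it J. Differential Geom.} 73 (2006), 319--350.
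\bibitem{Sag} N.~Sagman, Infinite energy equivariant harmonic maps, domination, and anti-de Sitter $3$-manifolds, arXiv:1911.06937.
\bibitem{Seo} D.~Seo, The topology of Schottky spaces in higher dimensions, arXiv:2607.00337.
\bibitem{Tol} D.~Toledo, Representations of surface groups in complex hyperbolic space, {\it J. Differential Geom.} 29 (1989), 125--133.
\bibitem{Xia} E.~Z.~Xia, The moduli of flat $\PU(2,1)$ structures on Riemann surfaces, {\it Pacific J. Math.} 195 (2000), 231--256.
\end{thebibliography}

\end{document}
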